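\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\zon}{\zo^n}
\newcommand{\prob}{{\rm Prob}}
\newcommand{\E}{{\rm E}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\proof}{\noindent{\bf Proof}\ }
\newcommand{\qed}{\ \nolinebreak\hfill\rule[-1.5pt]{5pt}{10.5pt}\medskip}
\newcommand{\myrule}{\par\noindent\rule{5cm}{0.5pt}\par}

\title{The optimal parallelism of constructions of\\ cryptographic pseudo-random generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract.} Zimand turned the Blum-Micali-Yao generator into an extractor, and then
found that the extractor works without iteration. We prove that the generator does not.
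In any fully black-box construction from a one-way permutation on $n$ bits, a round of
parallel calls multiplies the attainable output length by at most $1+O(\log n/n)$, no
matter how many (polynomially many) calls are made and how the answers are processed.
This is tight. Thus doubling the seed takes $\Theta(n/\log n)$ rounds, whereas earlier
results excluded only restricted types of one-round constructions. For regular one-way
functions of unknown regularity, we show that the shortest seed of a $d$-round
construction has length $\Theta(n+n^2/(d\log n))$, even if the stretch is a single bit.
The upper bound includes a generator with seed length $2n+{\rm polylog}(n)$.
\smallskip

\section{Introduction}

The classical way to obtain many pseudo-random bits is by iteration. Given a one-way
permutation $f$ of $\zon$, the generator of Blum and Micali~\cite{BM} and Yao~\cite{Yao}
walks along the orbit $x, f(x), f^2(x),\ldots$ and releases hard-core bits~\cite{GL} on
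the way. Every call to $f$ has to wait for the preceding one. A step yields $O(\log n)$
bits, and so about $n/\log n$ consecutive steps pass before the output is twice as long as
the seed. Running several orbits side by side does not help, because each of them needs
its own starting point.

Zimand~\cite{Zim} proved that the same procedure is an extractor when the table of $f$ is
derived from a weakly-random string. He went on to replace the orbit by the points
$x,x+1,x+2,\ldots$, and obtained an extractor in which all accesses to the table can be
made at once. It is natural to ask whether this second step can be carried back to
cryptography. Is there some way, however complicated, of choosing the calls and of
combining the answers that gives a long pseudo-random string after only a few rounds of
calls?

The question has been studied in the model of fully black-box constructions~\cite{RTV}, to
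which the standard constructions belong. Gennaro, Gertner, Katz and Trevisan~\cite{GGKT}
showed that a call buys at most $O(\log n)$ bits of stretch. This restricts the number of
calls, but not the number of rounds. Viola~\cite{Vio} ruled out linear stretch from
one-way functions when there is one round and the answers are processed by a
constant-depth circuit (see also Lu~\cite{Lu}). Bronson, Juma and
Papakonstantinou~\cite{BJP} asked whether composition is needed if one starts from a
one-way permutation or from a generator with small stretch, and they excluded three
classes of one-round constructions. Miles and Viola~\cite{MV} excluded one-round
constructions that output bits of the answers. As far as we know, the question was open
for unrestricted constructions even in the case of one round.

We answer it for every number of rounds. A $d$-round construction with seed length $N$
and output length $M$ must satisfy
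\[
M\le N\cdot\big(1+O(\log n/n)\big)^d
\]
(Theorem~\ref{t:perm} and Corollary~\ref{c:perm}). Applying one Blum-Micali-Yao step to
every block of the current string, $d$ times over, attains this rate. Hence linear stretch
requires $\Omega(n/\log n)$ rounds, and polynomial stretch requires $\Omega(n)$ rounds. The
same is true if the building block is a generator that stretches by one bit.

The second part of the paper concerns regular one-way functions, that is, functions whose
nonempty preimage sets have a common size, which is not known to the construction. Here it
is a challenge to gain even one bit. Goldreich, Krawczyk and Luby~\cite{GKL} did so with
seed length about $n^3$, and Haitner, Harnik and Reingold~\cite{HHR} with seed length
$O(n\log n)$. Yu, Li and Weng~\cite{YLW} reached $n\cdot\omega(1)$, and $O(n)$ if the
hardness of the function is known. All these generators are highly sequential. Mazor and
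Zhang~\cite{MZ} gave a one-round generator, at the price of seed length $O(n^2)$. On the
negative side, Holenstein and Sinha~\cite{HS} proved that $\Omega(n/\log n)$ calls are
necessary. Their theorem leaves room for a generator that has both one round and a linear
seed. We show that there is none, and we determine the whole trade-off up to constant
factors: with $d$ rounds, the optimal seed length is
\[
\Theta\Big(n+\frac{n^2}{d\log n}\Big)
\]
(Theorems~\ref{t:regular} and~\ref{t:upper}). The construction that matches the lower
bound refines those in~\cite{YLW,MZ}. At the sequential end it has seed length
$2n+{\rm polylog}(n)$, and it needs no knowledge of the hardness.

The test behind the first result is short enough to be given here. On input $z$, it picks
a polynomially long list of random points and cuts the list at a random place. It allows
$f$ to take \emph{every} value at the points before the cut, and \emph{no} value at the
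points after the cut. It accepts if some computation of the generator with this altered
oracle outputs $z$. We show that such a test never helps to invert $f$, and that it
breaks every generator which stretches too much in too few rounds.

Our lower bounds have the same scope as the first main theorem of~\cite{HS}. The
construction calls $f$ at one input length, and the security proof is black-box and
receives no advice about $f$. Some requirement on the security proof is unavoidable~\cite{MV}.
The bounds hold all the more for arbitrary one-way functions, but for those they fall short
of the seed length $\tilde O(n^3)$ of Vadhan and Zheng~\cite{VZ}.

\section{Definitions}

Notations: $x\odot y$ is the concatenation of two strings, $x\cdot y$ is their inner product
modulo $2$, $U_m$ is a uniformly distributed $m$-bit string, and $|A|$ is the size of a set
$A$. Logarithms are in base $2$. A function is identified with the set of its pairs
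$(x,f(x))$, and so it is a special case of a relation.

\begin{definition}
\emph{(Construction)} A construction with parameters $(n,N,M,t,d)$ is a deterministic
algorithm $G$ that has a seed $v\in\zo^N$ and an oracle $f\colon\zon\to\zon$, and outputs
$G^f(v)\in\zo^M$. It makes at most $t$ queries, arranged in at most $d$ rounds. The
queries in a round are determined by $v$ and by the answers in the earlier rounds.
\end{definition}

No bound is placed on the running time. We may assume that $G$ never repeats a query,
that $t\ge2$, and that $1\le d\le t$. A \emph{test} is a function $D\colon\zo^M\to\zo$. Its
\emph{advantage} against $G^f$ is $\prob(D(G^f(U_N))=1)-\prob(D(U_M)=1)$.

\begin{definition}
\emph{(Black-box security)} Let $\mathcal F$ be a class of functions, $\epsilon>0$ and
$q\ge2$. The construction $G$ is $(\epsilon,q)$-black-box for $\mathcal F$ if there is a
probabilistic algorithm $A$, making at most $q$ oracle queries, such that for every
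$f\in\mathcal F$ and every test $D$ with advantage at least $\epsilon$ against $G^f$,
\[
\prob_{x}\big(A^{f,D}(f(x))\in f^{-1}(f(x))\big)\ge 1/q.
\]
A family of constructions, one for each large $n$, is fully black-box if $t$ is polynomial
in $n$ and, for every inverse polynomial $\epsilon$, the above holds with $q$ polynomial in
$n$.
\end{definition}

We assume that $A$ never repeats a query and that it queries $f$ at its output. This
changes $q$ by at most one. Our tests will be chosen at random, and the next lemma is the
form in which the definition is used.

\begin{lemma}
\label{l:average}
If $(f,D)$ is a random pair with $f\in\mathcal F$ and with expected advantage at least
$2\epsilon$, then $A$ inverts with overall probability at least $\epsilon/q$.
\end{lemma}
\proof The advantage never exceeds $1$, so it is at least $\epsilon$ with probability at
least $\epsilon$.\qed

A \emph{run} consists of a seed and a complete sequence of query-answer pairs that $G$ may
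go through on this seed, with pairwise distinct answers. A run determines an output. It
\emph{lies in} a relation $F$ if all its pairs belong to $F$. A \emph{marked run} is a run
with one distinguished pair, and it lies in $F$ if all its \emph{other} pairs belong to
$F$. We write $c_F(z,y)$ for the number of marked runs that lie in $F$, have output $z$,
and have marked answer $y$. This number can only grow when pairs are added to $F$.

\section{Overview and comparison with earlier approaches}

The argument in~\cite{GGKT} makes every answer carry few random bits. It gives nothing when
$t$ is large, since then the answers together carry more entropy than the output can hold.
To break such a generator, a test has to look at all of $f$. The obvious test, which checks
whether $z$ is in the range of $G^f$, is too informative. Its verdict may hinge on where the
preimage of a given string is, and that is exactly what a security proof exploits.

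Simon~\cite{Sim}, and Haitner and Holenstein~\cite{HH}, show that an oracle is of no use for
inversion by showing that its answers hardly change when a preimage is planted at a random
place. We follow this principle, and obtain the required stability from monotonicity. As
the cut moves along the random list, the altered oracle only gains pairs, and so the verdict
changes at most once. A planted preimage looks like one more entry of the list, located at
the cut. Since the cut is random, this entry is unlikely to be the decisive one. (A random
threshold is used for a related purpose by Alon, Dinur and Venkitasubramaniam~\cite{ADV},
who bound the number of calls in constructions of pseudo-random functions.)

The alteration creates new runs, and the number of rounds enters when we count them. To
hit a point of the list costs almost $n$ bits of freedom. The free answer refunds these
bits, with a profit of $O(\log n)$, but the refund can only be spent in a later round.
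Thus $N$ bits of freedom pay for $O(N/n)$ hits in one round, however large $t$ is.

For regular functions we use the two-case plan of Holenstein and Sinha~\cite{HS}. If the
output of $G$ reveals none of the answers, then a cautious version of the range test is
harmless. If it reveals an answer, then the output is visibly non-random once the range of
$f$ is made small. Their implementation rests on a concentration inequality for polynomials
of degree $t$, which requires $t=o(n/\log n)$. We replace it by the stability argument above
and by a comparison of Laplace transforms. Both work for any polynomial $t$.

\section{Masked functions, masked tests}

Fix a set $Y\subseteq\zon$ of permitted answers and an integer $H\geq 1$. Let
\[
\rho=1/|Y|,\qquad \kappa=\log(2Ht),\qquad
\Delta=(N+3n)\big((1+17\kappa/n)^d-1\big).
\]
A \emph{layer} is a random subset of $\zon$. In Section~\ref{s:perm} we have $Y=\zon$, and
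a layer is one uniformly random point. In Section~\ref{s:regular}, a layer contains each
point independently with probability $\rho$.

\begin{definition}
A mask $\omega$ consists of independent layers $L_1,\ldots,L_{2H}$ and an independent
uniform index $j\in\{H+1,\ldots,2H\}$. Let $W=L_1\cup\cdots\cup L_j$. For a relation
$F\subseteq\zon\times Y$, put
\[
F^\omega=\{(x,y)\in F\mid x\notin L_1\cup\cdots\cup L_{2H}\}\ \cup\ (W\times Y).
\]
\end{definition}

For both kinds of layers, $k$ given distinct points all belong to $W$ with probability at
most $(2H\rho)^k$.

Let $L$ be a further layer, independent of $\omega$. Define
\[
F^-=\{(x,y)\in F\mid x\notin L\}^\omega,\qquad F^+=F^-\cup(L\times Y).
\]
If $F'\subseteq\zon\times Y$ agrees with $F$ at all points outside $L$, then
\begin{equation}
\label{e:sandwich}
F^-\subseteq (F')^\omega\subseteq F^+.
\end{equation}
A property of relations is \emph{monotone} if it is preserved under adding pairs.

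\begin{lemma}
\label{l:stable}
For every relation $F\subseteq\zon\times Y$ and every monotone property $P$,
\[
\prob_{\omega,L}\big(P(F^-)\ne P(F^+)\big)\le 1/H.
\]
\end{lemma}
\proof The list $(L_1,\ldots,L_j,L,L_{j+1},\ldots,L_{2H})$ has the same distribution for
all values of $j$, and so it is independent of $j$. Fix the list. Let $F_i$ be obtained from
$F$ by deleting the pairs at all points covered by the list, and then adding all pairs
$(x,y)$ with $y\in Y$ and $x$ in one of its first $i$ members. The relations $F_i$ increase
with $i$, so $P(F_i)\ne P(F_{i+1})$ for at most one $i$. Finally, $F^-=F_j$,
$F^+=F_{j+1}$, and $j$ is uniform over $H$ values.\qed

Suppose that a monotone property $P_z$ is given for each $z\in\zo^M$. The corresponding
\emph{masked test} is
\[
D_F(z)=P_z(F^{\omega_z}),
\]
where the masks $\omega_z$ are independent. It is monotone in $F$. The next lemma limits
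the number of strings that such a test accepts.

\begin{lemma}
\label{l:count}
Assume $|Y|\ge2^{n/8}$ and $\kappa\le n/16$, and let $f\colon\zon\to Y$.
\begin{itemize}
\item[(1)] There are nonnegative weights $w$ on runs, with total at most $2^{N+\Delta}$, such
that for every set $\mathcal S$ of runs and every $B>0$,
\[
\prob_\omega(\mbox{at least $B$ members of $\mathcal S$ lie in $f^\omega$})
\le w(\mathcal S)/B+t2^{-n}.
\]
\item[(2)] The same holds for marked runs whose marked answer is in $Y$, with total weight
at most $t\,|Y|\,2^{N+\Delta}$.
\end{itemize}
\end{lemma}
\proof (1) Only runs with answers in $Y$ are relevant. A \emph{deviation} is a pair $(x,y)$
with $y\ne f(x)$. If a run lies in $f^\omega$, then the queries of its deviations are in
$W$. Put $N_0=N$ and, for $i=1,\ldots,d$,
\[
J_i=\lceil 16(N_{i-1}+n)/n\rceil,\qquad N_i=N_{i-1}+\kappa J_i.
\]
Since $J_i\le17(N_{i-1}+n)/n$, we have $N_i+n\le(1+17\kappa/n)(N_{i-1}+n)$. Hence
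$N_d\le N_0+\Delta$ whenever $N_0\le N+2n$.

Call a run, or the part of it formed by its first few rounds, \emph{tame} if each of its
rounds $i$ has fewer than $J_i$ deviations. If it is tame and has $k$ deviations in all,
give it weight $(2H\rho)^k$, which bounds the probability that it lies in $f^\omega$.
Otherwise give it weight $0$. The first $i-1$ rounds determine the queries of round $i$,
and there are at most $(t|Y|)^k$ ways to answer them with $k$ deviations. So round $i$
multiplies the total weight by at most
\[
\sum_{k<J_i}(2Ht)^k\le2^{\kappa J_i}.
\]
By induction, the total weight after $i$ rounds is at most $2^{N_i}$.

Suppose that a run which is not tame lies in $f^\omega$. Then for some $i$ its first $i-1$
rounds are tame, and $W$ contains the queries of their deviations as well as $J_i$ queries
of round $i$. All these queries are distinct. As $2Ht\rho\le2^{-n/16}$, the probability that
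such a run exists is at most
\[
\sum_{i=1}^d2^{N_{i-1}}(2Ht\rho)^{J_i}\le d\,2^{-n}.
\]
Markov's inequality, applied to the number of tame members of $\mathcal S$ lying in
$f^\omega$, finishes the proof.

(2) Consider the construction whose seed is a triple $(v,e,y)$, with $e\le t$ and $y\in Y$.
It simulates $G$ on $v$, but omits the $e$-th query and uses $y$ as the answer. Distinct
marked runs of $G$ give distinct runs of this construction. Apply the argument above with
$N_0=N+\log t+\log|Y|\le N+2n$.\qed

\section{Generators from one-way permutations}
\label{s:perm}

In this section $Y=\zon$ and layers are single points.

\begin{lemma}
\label{l:permsafe}
Let $H\le2^n$, let $f$ be a uniformly random permutation, and let $D_f$ be a masked test. An
algorithm $A^{f,D_f}$ making $q$ queries inverts $f$ with probability at most $2q/H$.
\end{lemma}
\proof Let $a,b$ be independent uniform points, and let the challenge be $y=f(a)$. Denote by
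$f_a$, $f_b$ and $f_{ab}$ the results of making $f$ undefined at the indicated points. For
each $F$ among $f,f_a,f_b,f_{ab}$, let \emph{experiment $F$} be the execution of $A$ on $y$
with oracles $F$ and $D_F$, stopped after $q$ queries. Undefined values are reported as
$\bot$. The four experiments use the same masks and the same coins.

For $c\in\{a,b\}$, say that an execution \emph{notices} $c$ if it queries its first oracle at
$c$, or if it queries its second oracle at a string $z$ with
\[
D_{f_{ab}}(z)\ne D_{f_{ab}\cup(\{c\}\times Y)}(z).
\]

\emph{Step 1.} Experiment $f_a$ does not depend on $b$. When it makes a query $z$, the mask
$\omega_z$ has not yet been used. By~(\ref{e:sandwich}) and Lemma~\ref{l:stable}, with
$F=f_a$ and $L=\{b\}$, this query notices $b$ with probability at most $1/H$. A query to the
first oracle does so with probability $2^{-n}$. Thus experiment $f_a$ notices $b$ with
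probability at most $q/H$. By monotonicity, experiments $f_a$ and $f_{ab}$ coincide until
$b$ is noticed. So the same bound holds for experiment $f_{ab}$.

\emph{Step 2.} Exchange the values of $f$ at $a$ and $b$, and then exchange the names $a$ and
$b$. This preserves the distribution of $(f,a,b)$, and it changes neither $f_{ab}$ nor $y$.
Therefore experiment $f_{ab}$ also notices $a$ with probability at most $q/H$. Experiments
$f_{ab}$ and $f_b$ coincide until $a$ is noticed. Hence experiment $f_b$ queries $a$ with
probability at most $q/H$.

\emph{Step 3.} Experiment $f$ does not depend on $b$. As in Step 1, now with $F=f$ and
$L=\{b\}$, it differs from experiment $f_b$ with probability at most $q/H$. So it queries $a$
with probability at most $2q/H$, and $A$ cannot succeed without this query.\qed

\begin{theorem}
\label{t:perm}
Let $G$ be $(1/4,q)$-black-box for the class of permutations, and suppose that
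$\kappa=\log(32q^2t)$ is at most $n/16$. Then
\[
M+3n<(N+3n)(1+17\kappa/n)^d+2.
\]
\end{theorem}
\proof Take $H=16q^2$, so that $\kappa=\log(2Ht)$, and suppose that $M\ge N+\Delta+2$. Let
$P_z(F)$ say that some run with output $z$ lies in $F$, and let $D_f$ be the masked test.

Fix a permutation $f$. Every computation of $G^f$ is a run, and its queries meet a layer of
the relevant mask with probability at most $2Ht2^{-n}=2^{\kappa-n}$. If they meet none, the
output is accepted. By Lemma~\ref{l:count} with $B=1$, a uniform string is accepted with
probability at most $2^{N+\Delta-M}+t2^{-n}\le1/4+2^{\kappa-n}$. Since $n\ge16\kappa\ge80$,
the expected advantage is at least $1/2$.

Now let $f$ be uniformly random. By Lemma~\ref{l:average}, $A$ inverts with probability at
least $1/(4q)$. By Lemma~\ref{l:permsafe}, it inverts with probability at most $1/(8q)$. This
is a contradiction.\qed

\begin{corollary}
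\label{c:perm}
A fully black-box $d$-round construction from one-way permutations, with $M>N$, satisfies
$N\ge n-O(\log n)$ and $M\le N(1+O(\log n/n))^d$. In particular, for a constant $\gamma>0$,
it needs $d=\Omega(n/\log n)$ if $M\ge(1+\gamma)N$, and $d=\Omega(n)$ if $M\ge N^{1+\gamma}$.
\end{corollary}
\proof Membership in the range of $G^f$ is a test with advantage at least $1/2$, and all its
values can be computed with $t2^N$ queries to $f$. An algorithm that makes $Q$ queries, one of
them at its output, inverts a random permutation with probability at most $Q/2^n$. So
$q+t2^N\ge2^n/q$, which is the first assertion. Theorem~\ref{t:perm} now gives
$M-N=O(N)\cdot((1+17\kappa/n)^d-1)$ with $\kappa=O(\log n)$. The rest follows from the
inequality $1+C(u-1)\le u^C$, valid for $C,u\ge1$.\qed

The bound is attained. Let $N\ge4n$. Reserve $2n$ bits for a Toeplitz matrix with
$\lceil\log n\rceil$ rows, which defines a hard-core function~\cite{GL}. Replace every
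remaining complete $n$-bit block $x$ by $f(x)$ followed by the hard-core bits of $x$. This is
a one-round generator that multiplies the length by $1+\Omega(\log n/n)$, and it can be
repeated for as long as the length remains polynomial.

The corollary also applies to black-box constructions that increase the stretch of a generator
$g\colon\zo^{2n}\to\zo^{2n+1}$. Indeed, one can substitute
$g(x,r)=f(x)\odot r\odot(x\cdot r)$. This leaves the number of rounds unchanged and,
by~\cite{GL}, yields a fully black-box construction from the permutation $f$.

\section{Generators from regular one-way functions}
\label{s:regular}

Throughout this section $M>N$, $\epsilon=1/(2000t^2)$, and $G$ is $(\epsilon,q)$-black-box for
the class of regular functions. We take $H=16tq^2/\epsilon$, and so $\kappa=O(\log(qt))$. We
aim at a contradiction from the assumption
\begin{equation}
\label{e:assume}
d\,(N+n)\log(qt)<c\,n^2,
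\end{equation}
where $c>0$ is a sufficiently small absolute constant. The assumption makes $d\kappa/n$ small,
and therefore
\[
\kappa\le n/16\qquad\mbox{and}\qquad\Delta\le34(N+3n)d\kappa/n\le n/8.
\]
We call a quantity \emph{tiny} if it is at most $(qt)^{O(1)}2^{-\Omega(n)}$, with absolute
implied constants. Since $1\le\log(qt)<cn$, we can choose $c$ so that each of the finitely many
tiny quantities below is smaller than any prescribed power of $1/(qt)$.

It is convenient to work with uniformly random functions $f\colon\zon\to Y$, where $|Y|=2^h$
for an integer $h$ with $n/8\le h\le n/2$. Such a function and an independent uniform
$y^*\in Y$ can be sampled as follows. Choose $y^*$, a uniformly random function
$f_0\colon\zon\to Y\setminus\{y^*\}$, and a layer $L$. Let $f$ be equal to $y^*$ on $L$ and to
$f_0$ elsewhere.

Consider a test whose value $D_f(z)$ is determined by $f$, $z$ and the mask $\omega_z$. We call
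it \emph{stable} if, for every fixed $y^*$, $f_0$ and $z$,
\[
\prob_{L,\omega_z}\big(D_f(z)\ne D_{f_0}(z)\big)\le5t/H.
\]
By~(\ref{e:sandwich}) and Lemma~\ref{l:stable}, every masked test is stable.

\begin{lemma}
\label{l:funcsafe}
For a uniformly random $f\colon\zon\to Y$, a stable test has expected advantage less than
$3\epsilon$ against $G^f$.
\end{lemma}
\proof The execution of $A^{f_0,D_{f_0}}(y^*)$ is independent of $L$. It coincides with that of
$A^{f,D_f}(y^*)$ until a point of $L$ is queried or the two tests disagree on a query. Each
query to the test uses a fresh mask, and $\rho\le1/H$. Therefore $A^{f,D_f}(y^*)$ finds a
preimage of $y^*$ with probability at most $5tq/H<\epsilon/(2q)$.

We turn $f$ into a regular function $\tilde f$ with range $Y$. From every preimage set with more
than $2^{n-h}$ points, select the surplus points uniformly at random, and distribute them among
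the preimage sets that are too small. By the Chernoff bound, except with tiny probability, no
preimage set has more than $(1+2^{-n/8})2^{n-h}$ points. Given such an $f$, each point is
changed with probability at most $2^{-n/8}$. So replacing the oracle $f$ by $\tilde f$, while
keeping the test $D_f$, affects an execution of $G$ or of $A$ with tiny probability.

Suppose that the expected advantage against $G^f$ is at least $3\epsilon$. Then the expected
advantage against $G^{\tilde f}$ is at least $2\epsilon$. The challenge $\tilde f(U_n)$ is
uniform in $Y$. By Lemma~\ref{l:average}, $A^{\tilde f,D_f}(y^*)$ succeeds with probability at
least $\epsilon/q$. Hence $A^{f,D_f}(y^*)$ succeeds with probability at least $\epsilon/(2q)$,
a contradiction.\qed

We begin with a large range. Fix a set $Y_1\subseteq\zon$ of size $2^{\lfloor n/2\rfloor}$,
and use masks with $Y=Y_1$. Say that $y$ is \emph{heavy} for $z$ in $F$ if
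$c_F(z,y)\ge|Y_1|/H$. The cautious range test is the following.

\myrule

Input: $z\in\zo^M$.

Accept if some run with output $z$ lies in $f$ and has no answer that is heavy for $z$ in
$f^{\omega_z}$.

Otherwise reject.

\myrule

\begin{lemma}
\label{l:cautious}
The cautious range test is stable.
\end{lemma}
\proof Fix $y^*$, $f_0$ and $z$, and form $F^-$ and $F^+$ from $F=f_0$. Both $f^\omega$ and
$f_0^\omega$ lie between them. For a relation $F'$, let $Q(F')$ say that some run with output
$z$ lies in $f_0$ and has no answer that is heavy for $z$ in $F'$. The negation of $Q$ is
monotone. So $Q(F^-)=Q(F^+)$ except with probability $1/H$. When this equality holds, the two
verdicts can differ in two ways.

\emph{Case 1: $D_{f_0}(z)=1$ and $D_f(z)=0$.} Then $Q(F^+)$ holds. The first run that witnesses
it must have a query in $L$, for otherwise this run would make $D_f$ accept. The run is
determined by $W\cup L$, by $j$, and by the layers with index greater than $j$. Given these,
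any particular point belongs to $L$ with probability at most
\[
\frac{\rho}{1-(1-\rho)^{j+1}}\le\frac2H,
\]
where we used $(j+1)\rho\le1$. So this case has probability at most $2t/H$.

\emph{Case 2: $D_{f_0}(z)=0$ and $D_f(z)=1$.} Then $Q(F^-)$ fails, and so a run that makes $D_f$
accept has a query in $L$. It has only one, because its answers are distinct. Two things
follow. First, one of the marked runs counted by $c_{f_0}(z,y^*)$ has its marked query in $L$.
Second, $y^*$ is not heavy in $f^\omega$, and hence not in $F^-$.

If $c_{f_0}(z,y^*)<2|Y_1|/H$, the first event has probability at most $2/H$. Otherwise, the
second event requires that at least half of these marked runs fail to lie in $F^-$. Each of them
fails with probability at most $(2H+1)t\rho$. By Markov's inequality the second event then has
tiny probability, which is less than $2/H$.

Altogether the verdicts differ with probability at most $(2t+3)/H\le5t/H$.\qed

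Consequently the test must reject most outputs of the generator. This means that the output
comes close to revealing one of the answers. Let $K=8Ht^22^\Delta$ and
\[
S_f=\big\{(z,y)\in\zo^M\times Y_1\ \big|\
\prob_\omega(\mbox{$y$ is heavy for $z$ in $f^\omega$})\ge1/(4t)\big\}.
\]

\begin{lemma}
\label{l:reveal}
\begin{itemize}
\item[(1)] $|S_f|\le K2^N$ for every $f\colon\zon\to Y_1$.
\item[(2)] If $(z,y)\in S_f$, $f(x)=y$, and $f'\colon\zon\to Y_1$ differs from $f$ only at $x$,
then $(z,y)\in S_{f'}$.
\item[(3)] With probability at least $1/2$ over uniform $f$ and $v$, the computation of $G^f(v)$
is a run having an answer $y$ with $(G^f(v),y)\in S_f$.
\end{itemize}
\end{lemma}
\proof (1) Let $(z,y)\in S_f$. By Lemma~\ref{l:count}(2) with $B=|Y_1|/H$, the marked runs with
output $z$ and marked answer $y$ have weight at least $|Y_1|/(8Ht)$. The total weight is at most
$t|Y_1|2^{N+\Delta}$.

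(2) A marked run with marked answer $y$ has no other pair with answer $y$. Hence
$c_{(f')^\omega}(z,y)\ge c_{f^\omega}(z,y)$ for every mask.

(3) The cautious range test accepts only strings in the range of $G^f$. If it accepts the outputs
of a fraction $\alpha$ of the seeds, then it accepts at most $\alpha2^N$ strings, and its
advantage is at least $\alpha/2$. Lemmas~\ref{l:funcsafe} and~\ref{l:cautious} give
$\E\,\alpha<6\epsilon$. Two answers in a computation coincide with tiny probability. So, with
probability at least $3/4$, the computation is a run with a heavy answer. The probability that
some answer $y$ is heavy although $(G^f(v),y)\notin S_f$ is at most $t\cdot1/(4t)$.\qed

We want to transfer this information to functions with a much smaller range. The tool is the
following inequality. It says that drawing values from a short random list cannot make a sum much
more concentrated.

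\begin{lemma}
\label{l:laplace}
Let $a_x\colon Y_1\to[0,\infty)$ be finitely many functions, and let $k\ge8$. Define
$X=\sum_xa_x(y_x)$, where the $y_x$ are independent and uniform in $Y_1$. Define $X'$ in the same
way, except that a list of $k$ independent uniform elements of $Y_1$ is drawn first, and each $y_x$
is an independent uniform entry of the list. Then $\E X'=\E X$ and
\[
\E\,e^{-X'}\ge\E\,e^{-X}-6k^{-1/3}\,\E X.
\]
\end{lemma}
\proof The equality is clear. Let $m_x$ and $\hat m_x$ be the averages of $1-e^{-a_x}$ over $Y_1$
and over the list, respectively. Then $\hat m_x$ has mean $m_x$ and variance at most $m_x/k$.
Moreover,
\[
\E\,e^{-X}=\prod_x(1-m_x),\qquad\E\,e^{-X'}=\E\prod_x(1-\hat m_x),\qquad
m:=\sum_xm_x\le\E X.
\]
Put $\theta=k^{-1/3}\le1/2$. If some $m_x$ exceeds $1-\theta$, then
$\E\,e^{-X}\le\theta\le2\theta m$, and we are done.

Otherwise, let $b_x=\max(1-\hat m_x,\theta/2)$. By Chebyshev's inequality, the probability that
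$b_x\ne1-\hat m_x$ for some $x$ is at most $4m/(k\theta^2)=4\theta m$. For $b,b'\ge\theta/2$,
Taylor's formula gives
\[
\ln b\ge\ln b'+(b-b')/b'-2(b-b')^2/\theta^2.
\]
Take $b=b_x$ and $b'=1-m_x$. We have $\E\,b_x\ge b'$ and $\E(b_x-b')^2\le m_x/k$, and therefore
$\E\ln b_x\ge\ln(1-m_x)-2\theta m_x$. By Jensen's inequality,
\[
\E\prod_xb_x\ge e^{-2\theta m}\prod_x(1-m_x)\ge\E\,e^{-X}-2\theta m.
\]
All the products are in $[0,1]$, so the two errors add up to at most $6\theta m$.\qed

Let $r$ be the power of two with $4t^2\le r<8t^2$, and let $B=|Y_1|/(128r^2K)$.

\begin{lemma}
\label{l:transfer}
There is a set $Y_2\subseteq Y_1$ of size $2^{\lceil n/8\rceil}$ with the following property. With
probability at least $1/(20r)$ over a uniform $g\colon\zon\to Y_2$ and a uniform seed $v$, the
computation of $G^g(v)$ has an answer $y$ with $c_g(G^g(v),y)\ge2B$.
\end{lemma}
\proof Assign every point of $\zon$, independently and uniformly, to one of $r$ \emph{slices},
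numbered $0,\ldots,r-1$. Call a marked run \emph{spread} if its queries are in distinct slices and
its marked query is in slice $0$. For $f\colon\zon\to Y_1$ and $y\in Y_1$, let $p(z,y)$ be the number
of spread marked runs counted by $c_f(z,y)$, divided by $2^N|Y_1|$.

This number does not depend on the values of $f$ on slice $0$. Suppose that those values are chosen
at random, in any way that makes each of them uniform in $Y_1$. Then $p(z,y)$ is the probability that
the computation on a random seed is a run with output $z$, with queries in distinct slices, and with
answer $y$ to a query in slice $0$. In particular, $\sum_{z,y}p(z,y)\le1$.

\emph{Step 1.} Let $f$ be uniformly random. Consider the event in Lemma~\ref{l:reveal}(3), and the
first query whose answer is as stated there. With conditional probability at least
$(1/r)(1-t^2/r)\ge3/(4r)$, marking this query gives a spread marked run. By Lemma~\ref{l:reveal}(2),
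for every marked run with output $z$ and marked pair $(x,y)$,
\[
\prob_f\big(\mbox{it lies in $f$},\ f(x)=y,\ (z,y)\in S_f\big)
\le\frac1{|Y_1|}\prob_f\big(\mbox{it lies in $f$},\ (z,y)\in S_f\big).
\]
Summing over the spread marked runs and averaging over the slices, we obtain
\[
\E\sum_{(z,y)\in S_f}p(z,y)\ge\frac3{8r}.
\]
Put $s=8rK2^N$ and $\varphi(u)=u-(1-e^{-su})/s$. For $u\ge0$,
\begin{equation}
\label{e:phi}
\max(0,u-1/s)\le\varphi(u)\le\min(u,su^2/2).
\end{equation}
Let $\Phi=\sum_{z,y}\varphi(p(z,y))$. Since $|S_f|/s\le1/(8r)$, we get $\E\,\Phi\ge1/(4r)$.

\emph{Step 2.} Let $k=2^{\lceil n/8\rceil}/r$. We change the distribution of $f$ on one slice after
another. The slice receives its own list of $k$ independent uniform elements of $Y_1$, and each of its
points receives an independent uniform entry of the list.

Changing slice $0$ has no effect on $\Phi$. When another slice is changed, fix the partition into
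slices and the values on all the other slices. A spread marked run has at most one query in the slice
under consideration. Hence
\[
s\,p(z,y)=a_0+\sum_{x\ {\rm in\ the\ slice}}a_x(f(x)),
\]
where $a_0\ge0$ and the functions $a_x\ge0$ depend only on $(z,y)$ and on what was fixed. By
Lemma~\ref{l:laplace}, $\E\,\varphi(p(z,y))$ decreases by at most $6k^{-1/3}\,\E\,p(z,y)$. So
$\E\,\Phi$ decreases by at most $6k^{-1/3}$. The total loss $6rk^{-1/3}$ is tiny, and at the end
$\E\,\Phi\ge1/(8r)$.

\emph{Step 3.} Let $g$ be the final function. By~(\ref{e:phi}), the pairs with $p(z,y)<1/(8rs)$
contribute at most $1/(16r)$ to $\Phi$, and the sum of $p$ over the remaining pairs has expectation at
least $1/(16r)$. For each of the remaining pairs,
\[
c_g(z,y)\ge2^N|Y_1|/(8rs)=2B.
\]
By the interpretation of $p$ as a probability, the event in the statement has probability at least
$1/(16r)$.

Once the partition into slices is averaged out, the values of $g$ are independent uniform entries of
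the concatenation of the $r$ lists. This concatenation has a repeated element with probability at most
$(rk)^2/|Y_1|$, which is tiny. So it can be fixed, without repetitions, in such a way that the event
retains probability at least $1/(20r)$. Its elements form $Y_2$.\qed

\begin{theorem}
\label{t:regular}
There is an absolute constant $c>0$ such that every construction with $M>N$ that is
$(1/(2000t^2),q)$-black-box for the class of regular functions satisfies
\[
d\,(N+n)\log(qt)\ge c\,n^2.
\]
In particular, a fully black-box $d$-round construction has $N=\Omega(n+n^2/(d\log n))$.
\end{theorem}
\proof Assume~(\ref{e:assume}). Let $g$ be as in Lemma~\ref{l:transfer}, and use masks with $Y=Y_2$.
Let $D_g$ be the masked test for the monotone property
\[
P_z(F):\qquad\sum_{y\in Y_2}c_F(z,y)\ge B.
\]
Suppose that $c_g(z,y)\ge2B$ for some $y\in Y_2$. Each of these marked runs fails to lie in $g^\omega$
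with probability at most $2Ht/|Y_2|$, which is tiny. So $z$ is accepted with probability at least
$1/2$. It follows that the output of the generator is accepted with probability at least $1/(40r)$.

By Lemma~\ref{l:count}(2), a uniform string is accepted with probability at most
\[
\frac{t\,|Y_2|\,2^\Delta}{B}+t2^{-n}
=1024\,r^2Ht^3\cdot2^{2\Delta}\cdot\frac{|Y_2|}{|Y_1|}+t2^{-n}.
\]
This is tiny, because $2^{2\Delta}\le2^{n/4}$ and $|Y_2|/|Y_1|\le4\cdot2^{-3n/8}$. Thus the expected
advantage is at least $1/(80r)>3\epsilon$, contrary to Lemma~\ref{l:funcsafe}.

For the last assertion, recall that permutations are regular, so that $N\ge n-O(\log n)$ by
Corollary~\ref{c:perm}.\qed

\section{A generator with optimal seed length}

If $f$ is regular and $x,x'$ are independent and uniform, then given $f(x)$, the string
$x\odot f(x')$ is uniform on a set of size exactly $2^n$, whatever the regularity is. This observation
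underlies~\cite{YLW} and~\cite{MZ}. We take from~\cite{MZ} the chaining of several inputs and the idea
of guessing the hash value in the security proof. What we add is a hash function with a very short
key. It takes most of its bits from an extractor and the last few from a list-decodable code.

Let $\lambda=\lceil\log n\rceil$ and $\sigma=\lambda^2$. We use three known results.
\begin{itemize}
\item (Raz, Reingold and Vadhan~\cite{RRV}.) There is a polynomial-time function $\Ext(w,u_0)$, with
$w\in\zo^{2n}$, a seed $u_0$ of length ${\rm polylog}(n)$, and output length $n-a$ for some
$a=O(\sigma)$, such that $(u_0,\Ext(w,u_0))$ is $2^{-\sigma}$-close to uniform whenever $w$ has
min-entropy at least $n$ and $u_0$ is uniform and independent of $w$.
\item (Goldreich and Levin~\cite{GL}.) Given a procedure that predicts $\xi\cdot r$ for uniform
$r\in\zo^\sigma$ with probability at least $1/2+\gamma$, one can compute in time
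${\rm poly}(\sigma/\gamma)$ a list that contains $\xi$ with probability at least $1/2$.
\item (Sudan~\cite{Sud}.) Given $T$ points of ${\rm GF}(2^\sigma)^2$, one can find in probabilistic
polynomial time all polynomials of degree at most $2n$ passing through more than $2\sqrt{2nT}$ of them.
\end{itemize}
For $w\in\zo^{2n}$, let $p_w$ be the polynomial over ${\rm GF}(2^\sigma)$ whose coefficients are the
bits of $w$. For a pair $(\alpha,r)$ of $\sigma$-bit strings, let
$b(w,(\alpha,r))=p_w(\alpha)\cdot r$. For distinct $w,w'$ and a random pair, the two bits agree with
probability at most $1/2+n2^{-\sigma}$. With the key $u=(u_0,u_1,\ldots,u_{a+\lambda})$, define
\[
h_u(w)=\Ext(w,u_0)\odot b(w,u_1)\odot\cdots\odot b(w,u_{a+\lambda}).
\]
The key has ${\rm polylog}(n)$ bits, and the value has $n+\lambda$ bits.

\begin{lemma}
\label{l:hash}
Let $f$ be regular, let $x,x',u$ be independent and uniform, and let $w=x\odot f(x')$. Given a
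procedure that distinguishes $(u,f(x),h_u(w))$ from $(u,f(x),U_{n+\lambda})$ with inverse polynomial
advantage $\delta$, one can invert $f$ in polynomial time with inverse polynomial probability, using
the procedure and $f$ as oracles.
\end{lemma}
\proof Given $f(x)$ and $u$, the first $n-a$ bits of $h_u(w)$ are $2^{-\sigma}$-close to uniform on
average. Let $\gamma=\delta/(2(a+\lambda))$. By the hybrid argument and Yao's predictor~\cite{Yao},
there is an $i\le a+\lambda$ such that $b(w,u_i)$ can be predicted with probability at least
$1/2+\gamma$ from $u_i$ and from the view
\[
V=\big(V_0,\ u_1,\ldots,u_{i-1},\ \beta\big).
\]
Here $V_0=(f(x),u_0,\Ext(w,u_0))$, and $\beta$ consists of the bits $b(w,u_1),\ldots,b(w,u_{i-1})$.

With probability at least $\gamma/2$ over $(w,V)$, the predictor is correct with probability at least
$1/2+\gamma/2$ over $u_i=(\alpha,r)$. In that case, for at least a fraction $\gamma/4$ of the $\alpha$,
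it is correct with probability at least $1/2+\gamma/4$ over $r$. Run the Goldreich-Levin algorithm at
$m$ random points $\alpha$, obtaining lists of some polynomial size $\ell_0$. For a suitable polynomial
$m$, with probability at least $3/4$ the points are distinct and at least
$\gamma m/16>2\sqrt{2nm\ell_0}$ of the lists contain $p_w(\alpha)$. Sudan's algorithm then produces a
list containing $w$, and we test its members using $f$. Thus we have an algorithm $I$ that, on input
$V$, finds a preimage of $f(x)$ with probability at least $\gamma/4$.

It remains to supply the view. Since $\Ext$ has $2^{n-a}$ possible values, except with probability
$\gamma/8$ over $V_0$ the string $w$ is, given $V_0$, uniform on a set of size at least $\gamma2^a/8$.
For such a $V_0$, the collision probability of $\beta$, averaged over $u_1,\ldots,u_{i-1}$, is at most
\[
\frac8{\gamma2^a}+\Big(\frac12+n2^{-\sigma}\Big)^{i-1}\le C\,2^{-(i-1)},
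\qquad\mbox{where }C=8\cdot2^\lambda/\gamma+2.
\]
Let $\eta$ be the success probability of $I$ when $\beta$ is replaced by a uniform string. The
Cauchy-Schwarz inequality gives $\gamma/8\le\sqrt{C\eta}$. If $\Ext(w,u_0)$ is also replaced by a
uniform string, the success probability is still at least $\gamma^2/(64C)-2^{-\sigma}$, which is
inverse polynomial. The resulting view can be sampled from $f(x)$ alone, and $i$ can be guessed at
random.\qed

The generator is the following.

\myrule

Parameters: $1\le d\le\lceil(n+1)/\lambda\rceil$ and $\ell=\lceil(n+1)/(d\lambda)\rceil$.

Seed: a key $u$ and strings $x_0,x_1,\ldots,x_\ell\in\zon$.

Let $y_0=f(x_0)$. (This call is made together with those of the first round.)

Repeat the following $d$ times.

\qquad For $i=1,\ldots,\ell$ in parallel, let $y_i=f(x_i)$.

\qquad For $i=1,\ldots,\ell$, compute $h_u(x_i\odot y_{i-1})$, output its last $\lambda$ bits,

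\qquad\qquad and let its first $n$ bits be the new $x_i$.

\qquad Let $y_\ell$ be the new $y_0$.

Output $u\odot x_1\odot\cdots\odot x_\ell$.

\myrule

\begin{theorem}
\label{t:upper}
The above is a polynomial-time, fully black-box construction of a pseudo-random generator from any
regular one-way function. It has $d$ rounds, makes $O(n/\log n)$ calls, and has seed length
$O(n+n^2/(d\log n))$. For $d=\lceil(n+1)/\lambda\rceil$ the seed length is $2n+{\rm polylog}(n)$.
\end{theorem}
\proof The seed has $(\ell+1)n+{\rm polylog}(n)$ bits, there are $d\ell+1$ calls, and the output is
longer than the seed by $d\ell\lambda-n\ge1$ bits.

Call a state $(u,y_0,x_1,\ldots,x_\ell)$ \emph{fresh} if its components are independent, $y_0$ is
distributed as $f(U_n)$, and the others are uniform. Consider one round started in a fresh state. Its
result consists of $u$, $y_\ell$ and the $\ell$ hash values. Replace the hash values by uniform strings
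in the order $i=1,\ldots,\ell$. When the $i$-th value is replaced, $y_{i-1}$ is independent of all the
other parts of the result, and these parts can be sampled from $u$ and $y_i$. So a procedure that
detects the replacement yields a distinguisher as in Lemma~\ref{l:hash}.

After all the replacements, the new state is fresh, and the bits that were output are uniform and
independent of it. We can therefore treat the rounds one after another, from the first to the last. At
the end the whole output is uniform. A test with advantage $\epsilon$ detects a randomly chosen one of
the $d\ell$ replacements with advantage $\epsilon/(d\ell)$, and Lemma~\ref{l:hash} gives the required
inverter.\qed

\end{document}
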